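\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}

\numberwithin{equation}{section}
{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\newtheorem{remark}[definition]{Remark}}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}

\newcommand{\actson}{\curvearrowright}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Gbar}{\overline{\Gamma}}
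\newcommand{\Xtil}{\widetilde{X}}
\newcommand{\mutil}{\widetilde{\mu}}
\newcommand{\Xh}{\widehat{X}}
\newcommand{\muh}{\widehat{\mu}}

\begin{document}

\begin{center}
{\boldmath\LARGE\bf W$^*$-superrigidity for Bernoulli actions of type III}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We prove that a Bernoulli crossed product of type III can remember the group and the action. Let $\Gamma$ be a torsion-free nonelementary hyperbolic group that does not split over a trivial or infinite cyclic subgroup. We show that every nontrivial nonsingular Bernoulli action of $\Gamma$ with uniformly comparable marginals of sufficiently small Dirichlet energy is cocycle superrigid with countable targets and W$^*$-superrigid. If $\Gamma$ has positive first $L^2$-Betti number, this includes actions of type III$_1$ on $\{0,1\}^\Gamma$. A generic one-relator group on three generators is an example.
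\end{abstract}

\section{Introduction}

For many nonamenable groups, a probability measure preserving (pmp) Bernoulli action can be reconstructed from its crossed product II$_1$ factor. For icc groups with property (T) and for nonamenable icc direct products, Popa's cocycle superrigidity theorems \cite{Pop05,Pop06} recover the action from its orbits, and the W$^*$-superrigidity theorems of \cite{Ioa10,IPV10} recover it from the von Neumann algebra.

If the marginal is allowed to depend on the coordinate, one obtains nonsingular Bernoulli actions and factors of type III, see \cite{VW17,BKV19}. In \cite{VV22a}, Vaes and Verjans raised the problem of rigidity for these factors. For a family of actions of free products $\Z \ast \Lambda$, they proved that a measure class on $\R$ built from the marginals is an isomorphism invariant within the family. They also explained why they did not aim for superrigidity. A nonamenable group with a Bernoulli action of type III satisfies $\beta_1^{(2)}(\Gamma) > 0$, by \cite[Theorem 3.1]{VW17}. The groups in the superrigidity theorems above all satisfy $\beta_1^{(2)}(\Gamma) = 0$. When $\beta_1^{(2)}(\Gamma) > 0$, even the pmp Bernoulli action with diffuse base has circle valued cocycles that cannot be untwisted \cite{PS09}.

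In this paper, we prove that W$^*$-superrigid Bernoulli actions of type III nevertheless exist. The cocycles coming from orbit equivalences take values in \emph{countable} groups, and such cocycles can be rigid for a geometric reason that is compatible with $\beta_1^{(2)}(\Gamma) > 0$.

We consider the following actions. Let $\Gamma$ be a group with a finite symmetric generating set $S$, let $(Y,\nu)$ be a standard probability space and let $C \geq 1$. A \emph{$C$-bounded Bernoulli action} is an action of the form
\begin{equation}\label{eq.bernoulli}
\Gamma \actson (X,\mu) = \prod_{h \in \Gamma} (Y,\mu_h) \; , \quad (g \cdot x)_h = x_{g^{-1}h} \; , \quad d\mu_h = \phi_h \, d\nu \; , \quad C^{-1} \leq \phi_h \leq C \; ,
\end{equation}
where the $\mu_h$ are probability measures. We call it \emph{nontrivial} if $\nu$ is not a Dirac measure. By Kakutani's criterion, the action is nonsingular if and only if the \emph{energy}
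$$\cE(\mu) = \sum_{s \in S} \sum_{h \in \Gamma} \|\phi_{sh} - \phi_h\|_{L^2(\nu)}^2$$
is finite.

We say that a nonelementary hyperbolic group $\Gamma$ \emph{has no cut pair} if $\partial \Gamma \setminus F$ is connected for every subset $F$ of the Gromov boundary with $|F| \leq 2$. This holds when $\partial \Gamma$ is the Menger curve. By \cite{Bow98}, it holds whenever $\Gamma$ is torsion-free and does not split over a trivial or infinite cyclic subgroup.

\begin{letterthm}\label{thm.main}
Let $\Gamma$ be a nonelementary hyperbolic group with no cut pair and no nontrivial finite normal subgroup. For every $C \geq 1$, there exists $\eps > 0$ such that every nontrivial $C$-bounded Bernoulli action $\Gamma \actson (X,\mu)$ with $\cE(\mu) \leq \eps$ is essentially free and ergodic, and $M = L^\infty(X) \rtimes \Gamma$ has the following properties.
\begin{enumerate}
\item The action is W$^*$-superrigid: if $M \cong L^\infty(Z) \rtimes \Lambda$ for an arbitrary essentially free ergodic nonsingular action of an arbitrary countable group $\Lambda$, then $\Lambda \actson Z$ is conjugate to an induction of $\Gamma \actson X$.
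\item The factor $M$ is full. It is of type II$_1$ if $\sum_h \|\phi_h - \phi\|_2^2 < +\infty$ for some $\phi \in L^2(\nu)$, and of type III$_1$ otherwise.
\end{enumerate}
\end{letterthm}

The conclusion of point 1 means that there are an injective homomorphism $\pi : \Gamma \to \Lambda$ and a $\pi$-equivariant nonsingular isomorphism of $X$ onto a subset $Z_0 \subset Z$ whose translates $k \cdot Z_0$, $k \in \Lambda/\pi(\Gamma)$, partition $Z$. Induction does not change a type III crossed product, so no stronger conclusion is possible. If $\Lambda \actson Z \times Z$ is ergodic, then $\pi$ is surjective. In particular, two actions covered by Theorem \ref{thm.main} have isomorphic crossed products if and only if they are conjugate.

For these groups, the necessary condition of \cite{VW17} is thus the only obstruction.

\begin{lettercor}\label{cor.existence}
Let $\Gamma$ be as in Theorem \ref{thm.main} and assume that $\beta_1^{(2)}(\Gamma) > 0$. There is a bounded function $f : \Gamma \to \R$ such that for all sufficiently small $t > 0$, the Bernoulli action
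$$\Gamma \actson \prod_{h \in \Gamma} (\{0,1\},\mu_h) \quad\text{with}\quad \mu_h(0) = \tfrac{1}{2} + t f(h)$$
is nonsingular, of type III$_1$ and W$^*$-superrigid.
\end{lettercor}

The corollary applies to generic groups with $m$ generators and $r$ relators, where $1 \leq r \leq m-2$. It also applies to the group $\langle s_i \, , \, i \in \Z/5\Z \mid s_i^3 , [s_i,s_{i+1}] \rangle$, see Example \ref{ex.groups}. By contrast, the type III actions of free products studied in \cite{VV22a} are never superrigid, see Remark \ref{rem.free}.

By \cite{HV12}, a nonamenable group measure space factor of a hyperbolic group has a unique Cartan subalgebra. So the main step towards Theorem \ref{thm.main} is the following result.

\begin{letterthm}\label{thm.cocycle}
Let $\Gamma$ be a nonelementary hyperbolic group with no cut pair. For every $C \geq 1$, there exists $\eps > 0$ such that the following holds for every $C$-bounded Bernoulli action $\Gamma \actson (X,\mu)$ with $\cE(\mu) \leq \eps$.
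\begin{enumerate}
\item The action is strongly ergodic and $\Gamma \actson X \times X \times [0,1]^\Gamma$ is ergodic.
\item Every $1$-cocycle $\Gamma \times X \to \Lambda$ with values in a countable group is cohomologous to a group homomorphism.
\end{enumerate}
\end{letterthm}

Countability of $\Lambda$ is essential: in the type III case, the Radon--Nikodym cocycle is not cohomologous to a homomorphism (Lemma \ref{lem.RN}). Our constant $\eps$ is not explicit, and we do not determine for which larger energies the conclusions remain true.

Other superrigid actions without an invariant probability measure are known, see \cite{PV08,VV22b} for orbit equivalence, and \cite[Proposition D]{Vae13} and \cite{DV21} for W$^*$-superrigidity. Those examples are built from homogeneous spaces. To our knowledge, no type III Bernoulli action was known to be superrigid in any of these senses.

We outline the proof of Theorem \ref{thm.cocycle}. Resampling a small proportion of the coordinates changes a cocycle on a sparse random subset of the Cayley graph. We remove these discrepancies by iterating a majority rule, in the spirit of Toom's stability theorem for cellular automata \cite{Too80}. Since $\Gamma$ has no cut pair, a discrepancy can survive $n$ steps only if the initial discrepancies contain the leaves of a branching tree of depth $n$ (Section \ref{sec.majority}). We then show that sparse equivariant random sets rarely contain such leaves (Section \ref{sec.sparse}). It follows that a small resampling does not change the cohomology class. From there, we conclude by Popa's malleability and weak mixing arguments \cite{Pop05}, in a nonsingular form as in \cite{PV08}.

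In the pmp setting, Fr\k{a}czyk \cite{Fra25} proved that sparse factor of iid subsets of exact groups are approximately hyperfinite, quantifying the solidity theorem of \cite{CI08}. We borrow his idea of distributing the information carried by a small set over the coordinates. In type III, however, hyperfiniteness does not exclude branching, and there is no mass transport principle. Small energy does not reduce the problem to the pmp case $\cE(\mu) = 0$ either. The Radon--Nikodym derivative of a single generator is in general unbounded, and it can be large precisely on the small sets that we have to control. Our key estimate, Proposition \ref{prop.sparse}, deals with this by studying a set of measure $e^{-L}$ at a distance proportional to $L$. At that scale, the gain from branching and the loss from the Radon--Nikodym derivatives are both exponential in $L$, and can be compared.

\section{Preliminaries}

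Throughout, $\Gamma$ is a nonelementary hyperbolic group with no cut pair and $S$ is a finite symmetric generating set. We write $|g|$ for the word length, $d(g,h) = |g^{-1}h|$ and $B_r = \{g \mid |g| \leq r\}$. Connectedness of subsets of $\Gamma$ refers to the Cayley graph with edges $\{g,gs\}$, $s \in S$. The Gromov product is
$$(g|h)_o = \tfrac{1}{2}\bigl(d(o,g) + d(o,h) - d(g,h)\bigr) \; , \quad (g|h) = (g|h)_e \; .$$
Note that $(g|h)_o + (o|h)_g = d(o,g)$. We fix $\delta \geq 0$ such that
\begin{equation}\label{eq.hyp}
(g|k)_o \geq \min\{(g|h)_o , (h|k)_o\} - \delta \quad\text{for all $g,h,k,o \in \Gamma$.}
\end{equation}

Fix a metric $\rho$ on the compact space $\Gbar = \Gamma \cup \partial\Gamma$. If $g_n \to \xi \in \partial \Gamma$, then $h_n \to \xi$ if and only if $(g_n|h_n) \to \infty$. Also, $(w|g) \geq (g|h)$ whenever $w$ lies on a geodesic from $g$ to $h$. By compactness, we get the first two of the following facts.
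\begin{itemize}
\item[(H1)] For every $\eta > 0$, there is a $D \geq 0$ such that $(g|h) > D$ implies $\rho(g,h) < \eta$.
\item[(H2)] For every $\eta > 0$, there is an $\eta' > 0$ with the following property. If $g,h \in \Gamma$ are at $\rho$-distance less than $\eta'$ from $\xi \in \partial \Gamma$, then every vertex of a geodesic from $g$ to $h$ is at $\rho$-distance less than $\eta$ from $\xi$.
\item[(H3)] The boundary $\partial \Gamma$ is connected and has no cut point, so it is locally connected \cite{BM91}. Its connected open subsets are therefore path connected.
\item[(H4)] The group $\Gamma$ has the rapid decay property \cite{Jol90,Har88}. So there is a $c_0 \geq 1$ such that the left regular representation satisfies $\bigl\| \sum_{g \in F} \lambda_g \bigr\| \leq c_0 (1+r)^{c_0} |F|^{1/2}$ for all $F \subset B_r$.
\end{itemize}

Given a Bernoulli action \eqref{eq.bernoulli} of finite energy, we have $g \cdot \mu = \prod_h \mu_{g^{-1}h}$. We define
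$$b : \Gamma \to \ell^2(\Gamma,L^2(\nu)) : b(g)_h = \phi_{g^{-1}h} - \phi_h \; .$$
Then $b(gk) = b(g) + \lambda_g b(k)$ and $\|b(g^{-1})\| = \|b(g)\| \leq |g| \, \cE(\mu)^{1/2}$.

For every standard probability space $V$ and $m \geq 1$, the diagonal action on $X^m \times V^\Gamma$ is a $C^m$-bounded Bernoulli action with base $Y^m \times V$. Its energy is at most $m^2 C^{2m} \cE(\mu)$. The interval $[0,1]$ always carries the Lebesgue measure.

\begin{lemma}\label{lem.change}
For all $C \geq 1$ and $\theta \in (0,1)$, there is a constant $K = K(C,\theta) > 0$ with the following property. Let $\mu$ and $\mu'$ be product measures on $Y^\Gamma$ whose marginals have densities $C^{-1} \leq \phi_h, \phi'_h \leq C$ with respect to $\nu$, and assume that $\Delta = \sum_h \|\phi'_h - \phi_h\|_2^2$ is finite. Then
$$\mu'(A) \leq e^{K \Delta} \, \mu(A)^{1-\theta} \quad\text{for every Borel set $A \subset Y^\Gamma$.}$$
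\end{lemma}
\begin{proof}
Put $q = 1/\theta$. Take $K_0$ such that $(1+r)^q \leq 1 + qr + K_0 r^2$ for all $r \in [-1,C^2]$. Applying this to $r = (\phi'_h - \phi_h)/\phi_h$, we get
$$\int_Y (\phi'_h/\phi_h)^q \, \phi_h \, d\nu \leq 1 + K_0 C \|\phi'_h - \phi_h\|_2^2 \; .$$
The partial products of $\prod_h (\phi'_h/\phi_h)(x_h)$ thus form a martingale that is bounded in $L^q(\mu)$. Its limit is $d\mu'/d\mu$, and $\|d\mu'/d\mu\|_q^q \leq e^{K_0 C \Delta}$. The lemma follows from H\"older's inequality.
\end{proof}

\section{A majority rule on hyperbolic groups}\label{sec.majority}

Given $D \geq 0$, put $R_0 = 2D + 4\delta + 1$ and let $R \geq R_0$ be an integer. A \emph{tripod at $v \in \Gamma$} is a triple $(v_1,v_2,v_3)$ in $\Gamma$ such that
$$R_0 \leq d(v,v_i) \leq R \;\;\text{for all $i$} \quad\text{and}\quad (v_i|v_j)_v \leq D \;\;\text{for all $i \neq j$.}$$
The following lemma is the only place where the absence of cut pairs is used.

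\begin{lemma}\label{lem.probes}
There exist $D$, $R$ and elements $a_1,\ldots,a_5 \in B_R$ with the following property. If $E \subset \Gamma$ contains no tripod at $e$, there is a connected set $P \subset \Gamma \setminus E$ such that for every $s \in S \cup \{e\}$, we have $s a_i \in P$ for at least three indices $i$.
\end{lemma}
\begin{proof}
In this proof, $s$ and $s'$ run over $S \cup \{e\}$. Choose distinct points $\zeta_1,\ldots,\zeta_5 \in \partial \Gamma$. Let $z_1,z_2 \in \Gbar$. By (H3), there is a compact connected subset of $\partial \Gamma \setminus \{z_1,z_2\}$ containing all the points $s \zeta_i$ that differ from $z_1$ and $z_2$. By compactness of $\Gbar \times \Gbar$, we find $\eta > 0$ and finitely many compact connected sets $Q_1,\ldots,Q_m \subset \partial \Gamma$ such that
\begin{itemize}
\item for all $j$ and $s$, we have $s \zeta_i \in Q_j$ for at least three indices $i$;
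\item for all $z_1,z_2 \in \Gbar$, there is a $j$ with $\rho(\{z_1,z_2\},Q_j) > 2\eta$.
\end{itemize}
Take $D$ as in (H1) for this $\eta$. This determines $R_0$. Choose $0 < \eta_1 \leq \eta$ such that the $\eta_1$-neighborhood of $\partial \Gamma$ does not meet $B_{R_0}$, and take $\eta'$ as in (H2) for $\eta_1$. Choose $a_i \in \Gamma$ with $\rho(s a_i, s\zeta_i) < \eta'/2$ for all $s$.

Assume that $s \zeta_i$ and $s' \zeta_{i'}$ belong to $Q_j$. Join them by a finite sequence of points of $Q_j$ with steps of size less than $\eta'/2$. Approximate these points within $\eta'/2$ by elements of $\Gamma$, starting with $s a_i$ and ending with $s' a_{i'}$, and connect consecutive elements by geodesics. This gives a path from $s a_i$ to $s' a_{i'}$ in the $\eta_1$-neighborhood of $Q_j$. So that neighborhood contains a finite connected set $P_j \subset \Gamma$ with $s a_i \in P_j$ whenever $s \zeta_i \in Q_j$. Take $R \geq R_0$ such that $B_R$ contains all the $a_i$ and all the $P_j$. Each $P_j$ then lies in $\Sigma = \{g \mid R_0 \leq |g| \leq R\}$.

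Assume that $E$ contains no tripod at $e$. A maximal subset of $E \cap \Sigma$ whose distinct elements have Gromov products at most $D$ has at most two elements. By (H1), the set $E \cap \Sigma$ lies in the $\eta$-neighborhood of two points $z_1,z_2$. Taking $j$ with $\rho(\{z_1,z_2\},Q_j) > 2\eta$, we get $P_j \cap E = \emptyset$.
\end{proof}

We fix $D$, $R$ and $a_1,\ldots,a_5$ for the rest of the paper. For $E \subset \Gamma$, we put
$$T(E) = \{v \in \Gamma \mid \text{$E$ contains a tripod at $v$}\} \; .$$
The map $T$ preserves inclusions and commutes with left translations. Lemma \ref{lem.probes} implies that $T(\Gamma) = \Gamma$.

Let $\cL$ be a set. For a map $F : \Gamma \to \cL$, we write
$$\partial F = \{v \in \Gamma \mid F(vs) \neq F(v) \;\text{for some $s \in S$}\} \; .$$
We define $F' : \Gamma \to \cL$ by the following \emph{majority rule}. If some value occurs at least three times in the list $F(va_1),\ldots,F(va_5)$, then $F'(v)$ is that value. Otherwise, $F'(v) = F(v)$. This rule commutes with left translations of $\Gamma$ and with permutations of $\cL$.

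\begin{lemma}\label{lem.majority}
We have $\partial F' \subset T(\partial F)$. If $B_R \cap \partial F = \emptyset$, then $F'(e) = F(e)$.
\end{lemma}
\begin{proof}
Let $v \notin T(\partial F)$ and apply Lemma \ref{lem.probes} to $E = v^{-1} \partial F$. The map $F$ is constant on $vP$, and $F'(vs)$ equals this constant for every $s \in S \cup \{e\}$. So $v \notin \partial F'$. If $B_R \cap \partial F = \emptyset$, then $F$ is constant on $B_R$, which gives the second statement.
\end{proof}

We next describe the sets $E$ with $e \in T^n(E)$. Define cones and shadows by
$$O(v) = \{h \in \Gamma \mid (h|v) > D + \delta\} \quad\text{and}\quad \Sh(a) = \{h \in \Gamma \mid (h|a) \geq |a| - D - 2\delta\} \; .$$
By \eqref{eq.hyp}, the three cones $O(v_i)$ of a tripod at $e$ are disjoint. Again by \eqref{eq.hyp},
\begin{equation}\label{eq.shadows}
\text{if $|a| = |a'|$ and $\Sh(a) \cap \Sh(a') \neq \emptyset$, then $d(a,a') \leq 2D + 6\delta$.}
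\end{equation}
We write $U(g,v) = g^{-1}(\Gamma \setminus O(v))$ and call the pair $(g,v)$ \emph{admissible} if $U(g,v) \subset \Sh(g^{-1})$.

\begin{lemma}\label{lem.trees}
There is a constant $c_1 > 0$, depending only on $\Gamma$ and the choices above, with the following property. Consider a Bernoulli action \eqref{eq.bernoulli} of finite energy and put, for $n \geq 1$,
$$G_n = \{g \in B_{nR} \mid \|b(g)\|^2 \leq c_1 \, \cE(\mu) \, n\} \; .$$
If $e \in T^n(E)$, there exist a tripod $(v_1,v_2,v_3)$ at $e$ and subsets $E_1,E_2,E_3 \subset E \cap G_n$ such that $|E_i| \geq 2^{n-2}$ and $(g,v_i)$ is admissible for all $g \in E_i$.
\end{lemma}
\begin{proof}
Take a tripod $(v_1,v_2,v_3)$ at $e$ contained in $T^{n-1}(E)$, and fix $i$. We construct a rooted tree whose nodes at level $k$ are labeled by elements of $T^{n-k}(E)$. The root is $e$ and its only child is $v_i$. Let $w$ be a node at level $1 \leq k < n$, with parent $w^-$. Choose a tripod at $w$ in $T^{n-k-1}(E)$. By \eqref{eq.hyp}, at least two of its points $w'$ satisfy $(w'|w^-)_w \leq D+\delta$. We take two such points as the children of $w$.

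We claim that along every branch $e = g_0, g_1,\ldots,g_n$, we have
\begin{equation}\label{eq.chain}
(g_{k+1}|g_l)_{g_k} > D + 2\delta \quad\text{for all $0 \leq k < l \leq n$.}
\end{equation}
This is clear for $k = l-1$. Assume that it holds for some $k \geq 1$. Since $(g_{k-1}|g_{k+1})_{g_k} \leq D+\delta$, it follows from \eqref{eq.hyp} that $(g_{k-1}|g_l)_{g_k} \leq D+2\delta$. Therefore $(g_k|g_l)_{g_{k-1}} \geq R_0 - D - 2\delta > D+2\delta$, which proves the claim by downward induction.

Distinct nodes at the same level have distinct labels. Otherwise, \eqref{eq.chain} and \eqref{eq.hyp} would give $(w'|w'')_w > D$ for the two children $w',w''$ of their last common ancestor $w$. In particular, the leaves are $2^{n-1}$ distinct elements of $E \cap B_{nR}$.

Let $g$ be a leaf and $h \notin O(v_i)$. We have $(v_i|g) > D+2\delta$ and $(h|v_i) \leq D+\delta$, so that $(h|g) \leq D+2\delta$. Hence $(g^{-1}h|g^{-1}) = |g| - (h|g) \geq |g| - D - 2\delta$. This shows that $(g,v_i)$ is admissible.

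It remains to prove that at least half of the leaves belong to $G_n$. Define $\beta(h) = \max_{a \in B_R} \|b(a)_h\|_2$. Then $\beta \in \ell^2(\Gamma)$ and $\|\beta\|_2^2 \leq |B_R| R^2 \cE(\mu)$. Choose a branch uniformly at random. Since $b(g_n) = \sum_{k=0}^{n-1} \lambda_{g_k} b(g_k^{-1} g_{k+1})$, we get
$$\E \, \|b(g_n)\|^2 \leq \E \, \Bigl\| \sum_{k=0}^{n-1} \lambda_{g_k} \beta \Bigr\|_2^2 = \sum_{k,l=0}^{n-1} \E \, \langle \beta , \lambda_{g_k^{-1} g_l} \beta \rangle \; .$$
For $k \leq l$ and given $g_k$, the element $g_k^{-1} g_l$ is uniformly distributed on a subset of $B_{(l-k)R}$ with at least $2^{l-k-1}$ elements. By (H4),
$$\E \, \|b(g_n)\|^2 \leq 2n \, \|\beta\|_2^2 \, \sum_{j=0}^\infty c_0 (1+jR)^{c_0} \, 2^{-(j-1)/2} \leq \tfrac{1}{2} \, c_1 \, \cE(\mu) \, n$$
for a suitable constant $c_1$. We conclude by Markov's inequality.
\end{proof}

\section{Sparse sets and almost invariant sections}\label{sec.sparse}

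A Borel set $A \subset X$ defines the equivariant random subset $A(x) = \{g \in \Gamma \mid g^{-1} \cdot x \in A\}$. We put
$$T(A) = \{x \in X \mid e \in T(A(x))\} \; .$$
Then $(T^n(A))(x) = T^n(A(x))$. Whether $x$ belongs to $T^n(A)$ depends only on $A(x) \cap B_{nR}$, and $T^n(A) \subset B_{nR} \cdot A$.

\begin{proposition}\label{prop.sparse}
There exist $\kappa > 0$ and $n_0 \geq 1$, and for every $C \geq 1$ an $\eps_0(C) > 0$, such that every $C$-bounded Bernoulli action with $\cE(\mu) \leq \eps_0(C)$ has the following property. For all $n \geq n_0$ and all Borel sets $A \subset X$,
\begin{equation}\label{eq.contracting}
\mu(A) < e^{-\kappa n} \quad\Longrightarrow\quad \mu(T^n(A)) \leq e^{-(\kappa + 2/5) n} \; .
\end{equation}
\end{proposition}
\begin{proof}
Take $\gamma \geq 1$ with $|B_R| \leq e^\gamma$, so that $|G_n| \leq e^{\gamma n}$. Put
$$\kappa = 100 \gamma \; , \quad \theta = \frac{1}{1010 \, \gamma} \; , \quad K = K(C,\theta) \; , \quad \eps_0(C) = \frac{1}{10 \, K c_1} \; .$$
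So $K \|b(g)\|^2 \leq n/10$ for all $g \in G_n$. Fix $n \geq 1$, write $L = \kappa n$ and let $\mu(A) < e^{-L}$. We have $T^n(A) \vartriangle T^n(A') \subset B_{nR} \cdot (A \vartriangle A')$ for every $A'$. Since the action is nonsingular, we may assume by approximation that $A$ depends only on the coordinates in a finite set $I \subset \Gamma$. We may also assume that $\mu(A) > 0$.

\medskip\noindent\emph{Step 1: a factorization of $1/\mu(A)$.} Put $\Xh = X \times [0,1]^\Gamma$, with the diagonal action and the product measure $\muh$. We only consider points $z = (x,u)$ for which the $u_h$ are distinct, so that $u$ orders the coordinates. For $J \subset I$, let $m_J(x)$ be the function obtained from $1_A$ by integrating out the coordinates in $I \setminus J$. For $h \in I$, put
$$w_h(x,u) = \frac{m_{J \cup \{h\}}(x)}{m_J(x)} \quad\text{where}\quad J = \{k \in I \mid u_k < u_h\} \; ,$$
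with the convention that $w_h(x,u) = 1$ if $m_J(x) = 0$. For $h \notin I$, put $w_h = 1$. For fixed $u$, the function $w_h$ depends only on the $x_k$ with $u_k \leq u_h$, and its integral over $x_h$ with respect to $\mu_h$ is identically $1$. For $U \subset \Gamma$, define $W^U = \prod_{h \in U} w_h$. The full product telescopes, so that
\begin{equation}\label{eq.telescope}
W^U(z) \, W^{\Gamma \setminus U}(z) = \mu(A)^{-1} > e^L \quad\text{for a.e.\ $z \in A \times [0,1]^\Gamma$.}
\end{equation}

Let $O_1,O_2,O_3 \subset \Gamma$ be disjoint and let $g_1,g_2,g_3 \in \Gamma$. Define the product measure $\mu'$ by $\mu'_h = \mu_{g_i^{-1}h}$ if $h \in O_i$, and $\mu'_h = \mu_h$ for all other $h$. Let $\muh'$ be the corresponding measure on $\Xh$. We claim that
\begin{equation}\label{eq.hybrid}
\int_{\Xh} \; \prod_{i=1}^3 W^{g_i^{-1} O_i}(g_i^{-1} \cdot z) \, d\muh'(z) = 1 \; .
\end{equation}
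Indeed, fix $u$. The integrand is the product of the finitely many factors $w_{g_i^{-1}h}(g_i^{-1} \cdot z)$ with $h \in O_i \cap g_i I$. Every $h$ occurs at most once. The factor indexed by $h$ depends only on the $x_k$ with $u_k \leq u_h$, and its integral over $x_h$ with respect to $\mu'_h$ equals $1$. Integrating out these $x_h$ in decreasing order of $u_h$ proves \eqref{eq.hybrid}. As a special case, $\int W^U d\muh = 1$ for all $U \subset \Gamma$.

\medskip\noindent\emph{Step 2: two exceptional sets.} Let $\Omega_1 \subset \Xh$ be the set of all $z$ for which there exist a tripod $(v_1,v_2,v_3)$ at $e$ and $g_1,g_2,g_3 \in G_n$ with
\begin{equation}\label{eq.bad}
\prod_{i=1}^3 W^{g_i^{-1} O(v_i)}(g_i^{-1} \cdot z) > e^{6L/5} \; .
\end{equation}
Fix the $v_i$ and $g_i$, and define $\mu'$ as above with $O_i = O(v_i)$. By \eqref{eq.hybrid}, the event \eqref{eq.bad} has $\muh'$-measure at most $e^{-120 \gamma n}$. The densities of $\mu'$ satisfy $\sum_h \|\phi'_h - \phi_h\|_2^2 \leq \sum_i \|b(g_i)\|^2$. By Lemma \ref{lem.change}, with the roles of the two measures exchanged, the event has $\muh$-measure at most
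$$e^{3n/10} \, e^{-120 (1-\theta) \gamma n} \leq e^{-119 \gamma n} \; .$$
There are at most $e^{6\gamma n}$ choices for the $v_i$ and $g_i$. Hence $\muh(\Omega_1) \leq e^{-113\gamma n} \leq e^{-L-n}$.

Let $\Omega_2 \subset \Xh$ be the set of all $z$ such that $W^{U \cup U'}(z) \geq e^{6L/5}$ for two sets $U,U'$ of the form $U(g,v)$ with $g \in G_n$ and $v \in B_R$. There are at most $e^{4\gamma n}$ such pairs of sets. By Markov's inequality, $\muh(\Omega_2) \leq e^{-116 \gamma n}$. So $|G_n| \, \muh(\Omega_2) \leq e^{-L}$.

\medskip\noindent\emph{Step 3: counting in two directions.} For $g \in G_n$, let $A_g$ be the set of all $z \in A \times [0,1]^\Gamma$ such that $W^{U(g,v)}(z) \geq e^{3L/5}$ for some $v \in B_R$ with $(g,v)$ admissible.

Take $z = (x,u) \notin \Omega_1$ with $x \in T^n(A)$. Apply Lemma \ref{lem.trees} to $E = A(x)$. There is an index $i$ such that
$$W^{g^{-1} O(v_i)}(g^{-1} \cdot z) \leq e^{2L/5} \quad\text{for all $g \in E_i$,}$$
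because otherwise we could choose $g_i \in E_i$ satisfying \eqref{eq.bad}. For $g \in E_i$, we have $g^{-1} \cdot x \in A$. Discarding a null set of $z$, it follows from \eqref{eq.telescope} that $g^{-1} \cdot z \in A_g$ for all $g \in E_i$. So $z$ belongs to at least $2^{n-2}$ of the sets $g \cdot A_g$, and
\begin{equation}\label{eq.forward}
\mu(T^n(A)) \leq e^{-L-n} + 2^{2-n} \sum_{g \in G_n} \muh(g \cdot A_g) \; .
\end{equation}

In the other direction, assume that $z \notin \Omega_2$ belongs to $A_g \cap A_{g'}$, as witnessed by $v$ and $v'$. By the definition of $\Omega_2$, the sets $U(g,v)$ and $U(g',v')$ cannot be disjoint. By admissibility, the shadows of $g^{-1}$ and $(g')^{-1}$ intersect. By \eqref{eq.shadows}, the point $z$ thus belongs to $A_g$ for at most $|B_{2D+6\delta}|$ elements $g$ of any given length. Writing $p(n) = |B_{2D+6\delta}| (nR+1) + 1$, we find that
$$\sum_{g \in G_n} \muh(A_g) \leq (p(n) - 1) \, \mu(A) + |G_n| \, \muh(\Omega_2) \leq p(n) \, e^{-L} \; .$$
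We now use Lemma \ref{lem.change}, H\"older's inequality and the equality $\theta (\gamma + \kappa) = 1/10$. They give
$$\sum_{g \in G_n} \muh(g \cdot A_g) \leq e^{n/10} \sum_{g \in G_n} \muh(A_g)^{1-\theta} \leq e^{n/10} \, |G_n|^\theta \, \bigl(p(n) e^{-L}\bigr)^{1-\theta} \leq p(n) \, e^{n/5} \, e^{-L} \; .$$
Together with \eqref{eq.forward}, we obtain
$$\mu(T^n(A)) \leq e^{-L} \bigl(e^{-n} + 4 \, p(n) \, 2^{-n} e^{n/5}\bigr) \; .$$
Since $\log 2 > 3/5$, the second factor is at most $e^{-2n/5}$ for all $n \geq n_0$, where $n_0$ does not depend on the action.
\end{proof}

We call a bounded Bernoulli action of finite energy \emph{contracting} if \eqref{eq.contracting} holds for all $n \geq n_0$ and all Borel sets $A$.

\begin{lemma}\label{lem.summable}
If $\Gamma \actson (X,\mu)$ is contracting, then $\sum_{k \geq 0} \mu(T^k(A))^{1/2} \to 0$ as $\mu(A) \to 0$.
\end{lemma}
\begin{proof}
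Take $k_0$ such that for every $k > k_0$, there is an integer $n \geq n_0$ with
$$\frac{k}{5\kappa+2} < n \leq \frac{k}{5\kappa+1} \; .$$
For fixed $k$, nonsingularity implies that $\mu(T^k(A)) \to 0$ as $\mu(A) \to 0$. So if $\mu(A)$ is small enough, the inequality $\mu(T^k(A)) < e^{-k/5}$ holds for all $k \leq k_0$. It then holds for all $k$, by induction. Indeed, let $k > k_0$ and take $n$ as above. We have $\mu(T^{k-n}(A)) < e^{-(k-n)/5} \leq e^{-\kappa n}$. By \eqref{eq.contracting}, it follows that $\mu(T^k(A)) \leq e^{-(\kappa+2/5)n} < e^{-k/5}$. The lemma follows by dominated convergence.
\end{proof}

Let $\cL$ be a countable set and let $\sigma : \Gamma \times X \to \Sym(\cL)$ be a $1$-cocycle. For a Borel map $f : X \to \cL$, we put
$$A_f = \{x \in X \mid f(s \cdot x) \neq \sigma(s,x) f(x) \;\text{for some $s \in S$}\} \; .$$
We call $f$ an \emph{invariant section} if $\mu(A_f) = 0$.

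\begin{theorem}\label{thm.stability}
Let $\Gamma \actson (X,\mu)$ be contracting. For every $\eta > 0$, there is an $\eta' > 0$ such that for all $\cL$, $\sigma$ and $f$ with $\mu(A_f) < \eta'$, there exists an invariant section $f_\infty$ with $\mu(\{f_\infty \neq f\}) < \eta$.
\end{theorem}
\begin{proof}
We work on an invariant conull set on which the cocycle identity holds everywhere. Define
$$F_x : \Gamma \to \cL : F_x(v) = \sigma(v,v^{-1} \cdot x) \, f(v^{-1} \cdot x) \; .$$
Then $F_{g \cdot x}(gv) = \sigma(g,x) F_x(v)$ and $\partial F_x = A_f(x)$. Let $F^k_x$ be the result of applying the majority rule $k$ times to $F_x$. Since the rule commutes with translations and with permutations of $\cL$, we still have
\begin{equation}\label{eq.equivariant}
F^k_{g \cdot x}(gv) = \sigma(g,x) F^k_x(v) \; .
\end{equation}
Put $X_k = B_R \cdot T^k(A_f)$. By Lemma \ref{lem.majority}, we have $\partial F^k_x \subset T^k(A_f(x))$. So if $x \notin X_k$, then $B_R \cap \partial F_x^k = \emptyset$, and therefore
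$$F^{k+1}_x(e) = F^k_x(e) = F^k_x(s) \quad\text{for all $s \in S$.}$$
By Lemma \ref{lem.change} with $\theta = 1/2$, we have $\mu(X_k) \leq c \, \mu(T^k(A_f))^{1/2}$, where $c$ depends only on the action. By Lemma \ref{lem.summable}, we can choose $\eta'$ such that $\sum_k \mu(X_k) < \eta$.

By the Borel--Cantelli lemma, for a.e.\ $x$, the sequences $(F^k_x(s))_k$ with $s \in S \cup \{e\}$ are eventually constant with a common value, which we call $f_\infty(x)$. By \eqref{eq.equivariant}, we have $f_\infty(s^{-1} \cdot x) = \sigma(s^{-1},x) f_\infty(x)$ for all $s \in S$ and a.e.\ $x$. Outside $\bigcup_k X_k$, we have $f_\infty = f$.
\end{proof}

\section{Cocycle superrigidity, proof of Theorem \ref{thm.cocycle}}

Given a bounded Bernoulli action $\Gamma \actson (X,\mu)$, write $(\Xtil,\mutil)$ for the product $X \times X \times [0,1]^\Gamma$. For $t \in [0,1]$, define
$$p_t : \Xtil \to X : p_t(x,y,u)_h = \begin{cases} y_h &\text{if $u_h < t$,}\\ x_h &\text{otherwise.}\end{cases}$$
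The maps $p_t$ are $\Gamma$-equivariant and satisfy $(p_t)_* \mutil = \mu$. Almost everywhere, $p_0(x,y,u) = x$ and $p_1(x,y,u) = y$. For every Borel map $q$ from $X$ to a countable set,
\begin{equation}\label{eq.continuity}
\mutil(\{q \circ p_r \neq q \circ p_t\}) \to 0 \quad\text{as $|r-t| \to 0$.}
\end{equation}
Indeed, if $q$ depends on $m$ coordinates, this measure is at most $m|r-t|$. The general case follows by approximating $q$ in measure.

\begin{lemma}\label{lem.malleable}
Assume that $\Gamma \actson \Xtil$ is contracting.
\begin{enumerate}
\item The action $\Gamma \actson X$ is ergodic.
\item For every $1$-cocycle $\om : \Gamma \times X \to \Lambda$ with values in a countable group, there is a Borel map $\Theta : \Xtil \to \Lambda$ such that $\Theta(g \cdot z) = \om(g,x) \, \Theta(z) \, \om(g,y)^{-1}$ for all $g \in \Gamma$ and a.e.\ $z = (x,y,u)$.
\end{enumerate}
\end{lemma}
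\begin{proof}
1.\ Since $T(\Gamma) = \Gamma$, every invariant subset of $\Xtil$ is fixed by $T$. By Lemma \ref{lem.summable}, invariant subsets of $\Xtil$ of sufficiently small measure are null. Let $A \subset X$ be invariant. By \eqref{eq.continuity}, the invariant set $p_r^{-1}(A) \vartriangle p_t^{-1}(A)$ is null when $|r-t|$ is small. It is then null for all $r$ and $t$. So $1_A(x) = 1_A(y)$ for a.e.\ $(x,y)$, and $A$ is null or conull.

2.\ Put $\om_t(g,z) = \om(g,p_t(z))$. Define the cocycle $\sigma : \Gamma \times \Xtil \to \Sym(\Lambda)$ by
$$\sigma(g,z) k = \om_r(g,z) \, k \, \om_t(g,z)^{-1} \; .$$
For the constant map $f = e$, the set $A_f$ consists of the $z$ with $\om_r(s,z) \neq \om_t(s,z)$ for some $s \in S$. By \eqref{eq.continuity} and Theorem \ref{thm.stability}, there is an invariant section whenever $|r-t|$ is small enough. This means that $\om_r$ and $\om_t$ are cohomologous. Subdividing $[0,1]$, we conclude that $\om_0$ and $\om_1$ are cohomologous.
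\end{proof}

\begin{proof}[{Proof of Theorem \ref{thm.cocycle}}]
By Proposition \ref{prop.sparse}, we can choose $\eps > 0$ such that $X^m \times V^\Gamma$ is contracting for all $1 \leq m \leq 8$ and all standard probability spaces $V$. By Lemma \ref{lem.malleable}, the action on $X^4 \times [0,1]^\Gamma \times [0,1]^\Gamma$ is ergodic, and so are its quotients. Theorem \ref{thm.stability}, applied to the trivial cocycle and $\cL = \{0,1\}$, says that almost invariant subsets of $X$ are close to invariant subsets. So $\Gamma \actson X$ is strongly ergodic, and point 1 is proven.

To prove point 2, we use the following observation. Let $Z_1$ and $Z_2$ be nonsingular $\Gamma$-spaces such that $Z_1 \times Z_2 \times Z_2$ is ergodic. Assume that $\Psi : Z_1 \times Z_2 \to \Lambda$ satisfies
$$\Psi(g \cdot z_1,g \cdot z_2) = \om'(g,z_1) \, \Psi(z_1,z_2) \, \om''(g,z_1)^{-1}$$
for $\Lambda$-valued cocycles $\om'$ and $\om''$ on $Z_1$. Then $\Psi$ is essentially independent of $z_2$. Indeed, the set of $(z_1,z_2,z_2')$ with $\Psi(z_1,z_2) = \Psi(z_1,z'_2)$ is invariant. It has positive measure because $\Lambda$ is countable, so it is conull.

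Let $\om : \Gamma \times X \to \Lambda$ be a cocycle and take $\Theta$ as in Lemma \ref{lem.malleable}. By the observation, with $Z_1 = X^2$ and $Z_2 = [0,1]^\Gamma$, we may view $\Theta$ as a function of $(x,y)$. By the observation with $Z_1 = X^2$ and $Z_2 = X$, the product $\Theta(x,y) \Theta(y,x')$ is essentially independent of $y$. Fixing a generic $x'$, we find Borel maps $\alpha_1,\alpha_2 : X \to \Lambda$ with $\Theta(x,y) = \alpha_1(x) \alpha_2(y)^{-1}$ almost everywhere. Therefore,
$$\alpha_1(g \cdot x)^{-1} \, \om(g,x) \, \alpha_1(x) = \alpha_2(g \cdot y)^{-1} \, \om(g,y) \, \alpha_2(y)$$
for all $g$ and a.e.\ $(x,y)$. The cocycle on the left is thus essentially independent of $x$, so it is a group homomorphism.
\end{proof}

\section{Proof of Theorem \ref{thm.main} and Corollary \ref{cor.existence}}

We need two more lemmas. The first one is automatic for pmp actions.

\begin{lemma}\label{lem.normal}
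For every $C \geq 1$, there is an $\eps > 0$ such that for every $C$-bounded Bernoulli action with $\cE(\mu) \leq \eps$, no infinite normal subgroup of $\Gamma$ admits a fundamental domain in $X$.
\end{lemma}
\begin{proof}
Put $K = K(C,1/2)$ and take $\eps$ with $16 K c_1 \eps < \log 2$. Assume that $N \lhd \Gamma$ is infinite, that $\mu(A) > 0$ and that the sets $(k \cdot A)_{k \in N}$ are disjoint. An infinite subgroup of a hyperbolic group contains an element of infinite order \cite[Chapter 8]{GH90}. Take such an element $k_0 \in N$. The subgroup $\langle k_0 \rangle$ is undistorted and has finite index in its centralizer \cite[Corollary III.$\Gamma$.3.10]{BH99}. So this centralizer meets $B_{2nR}$ in $O(n)$ elements.

By Lemma \ref{lem.trees} with $E = \Gamma$, we have $|G_n| \geq 2^{n-2}$. The set $N_n = \{g k_0 g^{-1} \mid g \in G_n\} \subset N$ thus has at least $c \, 2^n / n$ elements, with $c > 0$ independent of $n$. Every $k \in N_n$ satisfies $\|b(k)\|^2 \leq 8 c_1 \eps n + 2 \|b(k_0)\|^2$. Since $\mu(A) = (k \cdot \mu)(k \cdot A)$, Lemma \ref{lem.change} gives $\mu(k \cdot A) \geq \mu(A)^2 e^{-2K\|b(k)\|^2}$. We find $c' > 0$ such that
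$$1 \geq \sum_{k \in N_n} \mu(k \cdot A) \geq c' \, n^{-1} \, 2^n \, e^{-16 K c_1 \eps n} \quad\text{for all $n \geq 1$.}$$
This is impossible.
\end{proof}

The second lemma is used to determine the type. For a two-point base space, the type of a Bernoulli action was determined under a conservativeness condition in \cite{BKV19}. Fix an enumeration of $\Gamma$. The logarithm of the Radon--Nikodym cocycle is given by the a.e.\ convergent series
\begin{equation}\label{eq.RN}
\om_\mu(g,x) = \log \frac{d(g^{-1} \cdot \mu)}{d\mu}(x) = \sum_{h \in \Gamma} \bigl(\log \phi_{gh}(x_h) - \log \phi_h(x_h)\bigr) \; .
\end{equation}

\begin{lemma}\label{lem.RN}
Let $\Gamma \actson (X,\mu)$ be a $C$-bounded Bernoulli action of finite energy such that $\Gamma \actson \Xtil$ is ergodic. If $\om_\mu$ is cohomologous to a homomorphism $\Gamma \to \R$, then $\sum_h \|\phi_h - \phi\|_2^2 < +\infty$ for some $\phi \in L^2(\nu)$.
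\end{lemma}
\begin{proof}
Write
\begin{equation}\label{eq.coboundary}
\om_\mu(g,x) = H(g \cdot x) - H(x) + \chi(g)
\end{equation}
with $H : X \to \R$ Borel. Given $(x,y,u) \in \Xtil$, let $(x',y')$ be obtained from $(x,y)$ by exchanging $x_h$ and $y_h$ whenever $u_h < 1/2$. This defines an equivariant measure preserving map $\Xtil \to X \times X$. By \eqref{eq.RN},
$$\om_\mu(g,x') + \om_\mu(g,y') = \om_\mu(g,x) + \om_\mu(g,y) \; .$$
So the function $H(x') + H(y') - H(x) - H(y)$ is invariant, and hence essentially constant. Replacing a single $u_h$ by $1-u_h$, we see that $H(x) + H(y)$ is a.e.\ unchanged when $x_h$ and $y_h$ are exchanged. By Fubini's theorem, there is a Borel function $H_h : Y \to \R$ such that $H(x) - H_h(x_h)$ is essentially independent of $x_h$.

Comparing the dependence on $x_e$ of both sides of \eqref{eq.coboundary}, we find that $\log \phi_g - \log \phi_e$ and $H_g - H_e$ differ by a constant. After adding constants to the $H_h$, we may thus assume that $H_h = \log \phi_h - \psi$ for a single Borel function $\psi : Y \to \R$.

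Take $t_0 > 0$ such that $|\int e^{itH} d\mu| \geq 1/2$ for all $t \in [0,t_0]$. For finite $I \subset \Gamma$, the function $H(x) - \sum_{h \in I} H_h(x_h)$ does not depend on the coordinates in $I$. So $\prod_{h \in I} |\int e^{itH_h} d\mu_h|^2 \geq 1/4$. It follows that
$$\sum_{h \in \Gamma} \iint \bigl(1 - \cos\bigl(t (H_h(y) - H_h(y'))\bigr)\bigr) \, d\mu_h(y) \, d\mu_h(y') \leq \log 4 \quad\text{for all $t \in [0,t_0]$.}$$
Integrating over $t$ and using that $\phi_h \geq C^{-1}$, we get
\begin{equation}\label{eq.variance}
\sum_{h \in \Gamma} \iint \min\bigl\{1, |H_h(y) - H_h(y')|^2\bigr\} \, d\nu(y) \, d\nu(y') < +\infty \; .
\end{equation}
In particular, $H_h(y) - H_h(y') \to 0$ almost everywhere as $h \to \infty$. Since $|\log \phi_h| \leq \log C$, the function $\psi$ is essentially bounded. The $H_h$ are therefore uniformly bounded. By \eqref{eq.variance}, their means $r_h = \int H_h \, d\nu$ satisfy $\sum_h \|H_h - r_h\|_2^2 < +\infty$. Exponentiating, we find constants $t_h > 0$ with $\sum_h \|\phi_h - t_h \phi\|_2^2 < +\infty$, where $\phi = e^\psi / \int e^\psi d\nu$. Both $\phi_h$ and $\phi$ have integral $1$, so that $|1-t_h| \leq \|\phi_h - t_h \phi\|_2$. The lemma follows.
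\end{proof}

\begin{proof}[{Proof of Theorem \ref{thm.main}}]
Take $\eps$ small enough for Theorem \ref{thm.cocycle} and Lemma \ref{lem.normal}. Since $\nu$ is not a Dirac measure and $\phi_h \geq C^{-1}$, there is a $c < 1$ such that the diagonal of $Y \times Y$ has $(\mu_h \times \mu_k)$-measure at most $c$ for all $h,k$. So $\mu$ is nonatomic. For $g \neq e$, there are infinitely many disjoint pairs $\{h,gh\}$. Hence the action is essentially free.

By Theorem \ref{thm.cocycle}, the action is strongly ergodic. By \cite[Theorem C]{HI15}, the crossed product of an essentially free, strongly ergodic nonsingular action of a hyperbolic group is full. So $M$ is full. An amenable orbit equivalence relation is hyperfinite \cite{CFW81}, and on a nonatomic space it is then not strongly ergodic. So $M$ is nonamenable.

1.\ By \cite[Theorem A]{HV12}, the crossed product of an essentially free ergodic nonsingular action of a hyperbolic group is either amenable or has a unique Cartan subalgebra up to unitary conjugacy. So if $M \cong L^\infty(Z) \rtimes \Lambda$, we can choose an isomorphism that maps $L^\infty(X)$ onto $L^\infty(Z)$. By \cite{FM77}, the two actions are orbit equivalent.

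We now apply \cite[Lemma 2.4]{DV21}. It states that if an essentially free ergodic nonsingular action $\Gamma \actson X$ is cocycle superrigid with countable targets, then every stably orbit equivalent, essentially free action is conjugate to an induction of $\Gamma/N \actson X/N$, for a normal subgroup $N \lhd \Gamma$ that admits a fundamental domain in $X$. The hypothesis holds by Theorem \ref{thm.cocycle}. By Lemma \ref{lem.normal}, the group $N$ is finite, and hence trivial.

2.\ If $\sum_h \|\phi_h - \phi\|_2^2 < +\infty$, then $\phi$ is a probability density with $C^{-1} \leq \phi \leq C$. By Lemma \ref{lem.change}, the measure $\mu$ is equivalent to the invariant probability measure $(\phi \, \nu)^\Gamma$. So $M$ is of type II$_1$.

Conversely, assume that $M$ is not of type III$_1$. A full factor is not of type III$_0$, by \cite[Theorem 2.12]{Con74}. So $M$ is semifinite or of type III$_\lambda$ with $0 < \lambda < 1$. Accordingly, $\om_\mu$ is cohomologous to a cocycle with values in $\{0\}$ or in $\Z \log \lambda$. By Theorem \ref{thm.cocycle}, it is then cohomologous to a homomorphism. Lemma \ref{lem.RN} provides $\phi$ with $\sum_h \|\phi_h - \phi\|_2^2 < +\infty$.
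\end{proof}

\begin{proof}[{Proof of Corollary \ref{cor.existence}}]
For $f : \Gamma \to \R$, write $\cE(f) = \sum_{s \in S} \sum_h |f(sh) - f(h)|^2$. Since $\beta_1^{(2)}(\Gamma) > 0$, there is a function $f \notin \R + \ell^2(\Gamma)$ with $\cE(f) < +\infty$, see \cite{BV97}. We claim that $f$ can be chosen bounded.

The truncations $f_n = \max\{-n,\min\{f,n\}\}$ satisfy $\cE(f_n) \leq \cE(f)$. Assume that for every $n$, there is an $r_n \in \R$ with $f_n - r_n \in \ell^2(\Gamma)$. Since $\Gamma$ is nonamenable, $\|f_n - r_n\|_2^2$ is bounded by a fixed multiple of $\cE(f)$. Evaluating at $e$ shows that the sequence $r_n$ is bounded. If $r$ is a limit point, Fatou's lemma gives $f - r \in \ell^2(\Gamma)$, which is a contradiction.

We may thus assume that $|f| \leq 1$. Let $\nu$ be the uniform measure on $\{0,1\}$. For $0 < t \leq 1/4$, the action in the corollary is $2$-bounded and has energy $4t^2 \cE(f)$. So Theorem \ref{thm.main} applies when $t$ is small. Since $f \notin \R + \ell^2(\Gamma)$, the type is III$_1$.
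\end{proof}

\begin{example}\label{ex.groups}
The following groups satisfy the hypotheses of Corollary \ref{cor.existence}.
\begin{enumerate}
\item Fix $1 \leq r \leq m-2$ and let $\Gamma$ be given by $m$ generators and $r$ random cyclically reduced relators of length at most $\ell$. With probability tending to $1$ as $\ell \to \infty$, the group $\Gamma$ is torsion-free and hyperbolic, the presentation is aspherical and $\partial \Gamma$ is the Menger curve; see \cite{Cha95} and \cite[Section 1]{Mac10}. The Euler characteristic $1 - m + r$ equals $\beta_2^{(2)}(\Gamma) - \beta_1^{(2)}(\Gamma)$. Hence $\beta_1^{(2)}(\Gamma) \geq m - r - 1 \geq 1$.

\item The group $\Gamma = \langle s_i \, , \, i \in \Z/5\Z \mid s_i^3 , [s_i,s_{i+1}] \rangle$ acts simply transitively on the chambers of the right-angled hyperbolic building with pentagonal chambers and three chambers at each edge. It is hyperbolic and its boundary is the Menger curve \cite{Bou97,DO07}. The fixed points of a finite normal subgroup form a nonempty closed convex $\Gamma$-invariant set, which must be the whole building. So such a subgroup is trivial. Counting vertices, edges and chambers, the Euler characteristic is $5/9 - 5/3 + 1 = -1/9$. Hence $\beta_1^{(2)}(\Gamma) \geq 1/9$.
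\end{enumerate}
\end{example}

\begin{remark}\label{rem.free}
Theorem \ref{thm.main} needs an indecomposability assumption on $\Gamma$, however small the energy. In the type III Bernoulli actions of $\Z \ast \Lambda$ considered in \cite{VV22a}, the subgroup $\Z$ admits a fundamental domain, by \cite[Lemma 6.1]{VV22a}. Its orbits are therefore the orbits of a free action of any countably infinite group $G$. This gives an essentially free action of $G \ast \Lambda$ with the same orbits as $\Z \ast \Lambda$. The new action is not induced from a proper subgroup, because $\Lambda$ acts ergodically on $X \times X$. Choosing a group $G$ that does not embed into $\Z \ast \Lambda$, we see that the original action is not W$^*$-superrigid.
\end{remark}

\begin{thebibliography}{CFW81}\setlength{\itemsep}{0pt}

\bibitem[BH99]{BH99} M.R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}. Springer, Berlin, 1999.

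\bibitem[BKV19]{BKV19} M. Bj\"orklund, Z. Kosloff and S. Vaes, Ergodicity and type of nonsingular Bernoulli actions. \emph{Invent. Math.} \textbf{224} (2021), 573--625.

\bibitem[BM91]{BM91} M. Bestvina and G. Mess, The boundary of negatively curved groups. \emph{J. Amer. Math. Soc.} \textbf{4} (1991), 469--481.

\bibitem[Bou97]{Bou97} M. Bourdon, Immeubles hyperboliques, dimension conforme et rigidit\'e de Mostow. \emph{Geom. Funct. Anal.} \textbf{7} (1997), 245--268.

\bibitem[Bow98]{Bow98} B.H. Bowditch, Cut points and canonical splittings of hyperbolic groups. \emph{Acta Math.} \textbf{180} (1998), 145--186.

\bibitem[BV97]{BV97} M.E.B. Bekka and A. Valette, Group cohomology, harmonic functions and the first $L^2$-Betti number. \emph{Potential Anal.} \textbf{6} (1997), 313--326.

\bibitem[CFW81]{CFW81} A. Connes, J. Feldman and B. Weiss, An amenable equivalence relation is generated by a single transformation. \emph{Ergodic Theory Dynam. Systems} \textbf{1} (1981), 431--450.

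\bibitem[Cha95]{Cha95} C. Champetier, Propri\'et\'es statistiques des groupes de pr\'esentation finie. \emph{Adv. Math.} \textbf{116} (1995), 197--262.

\bibitem[CI08]{CI08} I. Chifan and A. Ioana, Ergodic subequivalence relations induced by a Bernoulli action. \emph{Geom. Funct. Anal.} \textbf{20} (2010), 53--67.

\bibitem[Con74]{Con74} A. Connes, Almost periodic states and factors of type III$_1$. \emph{J. Funct. Anal.} \textbf{16} (1974), 415--445.

\bibitem[DO07]{DO07} J. Dymara and D. Osajda, Boundaries of right-angled hyperbolic buildings. \emph{Fund. Math.} \textbf{197} (2007), 123--165.

\bibitem[DV21]{DV21} D. Drimbe and S. Vaes, Superrigidity for dense subgroups of Lie groups and their actions on homogeneous spaces. arXiv:2107.06159.

\bibitem[FM77]{FM77} J. Feldman and C.C. Moore, Ergodic equivalence relations, cohomology, and von Neumann algebras, II. \emph{Trans. Amer. Math. Soc.} \textbf{234} (1977), 325--359.

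\bibitem[Fra25]{Fra25} M. Fr\k{a}czyk, Infinitesimal containment and sparse factors of iid. arXiv:2512.09301.

\bibitem[GH90]{GH90} \'E. Ghys and P. de la Harpe (eds.), \emph{Sur les groupes hyperboliques d'apr\`es Mikhael Gromov}. Birkh\"auser, Boston, 1990.

\bibitem[Har88]{Har88} P. de la Harpe, Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint. \emph{C. R. Acad. Sci. Paris S\'er. I Math.} \textbf{307} (1988), 771--774.

\bibitem[HI15]{HI15} C. Houdayer and Y. Isono, Bi-exact groups, strongly ergodic actions and group measure space type III factors with no central sequence. \emph{Comm. Math. Phys.} \textbf{348} (2016), 991--1015.

\bibitem[HV12]{HV12} C. Houdayer and S. Vaes, Type III factors with unique Cartan decomposition. \emph{J. Math. Pures Appl.} \textbf{100} (2013), 564--590.

\bibitem[Ioa10]{Ioa10} A. Ioana, W$^*$-superrigidity for Bernoulli actions of property (T) groups. \emph{J. Amer. Math. Soc.} \textbf{24} (2011), 1175--1226.

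\bibitem[IPV10]{IPV10} A. Ioana, S. Popa and S. Vaes, A class of superrigid group von Neumann algebras. \emph{Ann. of Math.} \textbf{178} (2013), 231--286.

\bibitem[Jol90]{Jol90} P. Jolissaint, Rapidly decreasing functions in reduced C$^*$-algebras of groups. \emph{Trans. Amer. Math. Soc.} \textbf{317} (1990), 167--196.

\bibitem[Mac10]{Mac10} J.M. Mackay, Conformal dimension and random groups. \emph{Geom. Funct. Anal.} \textbf{22} (2012), 213--239.

\bibitem[Pop05]{Pop05} S. Popa, Cocycle and orbit equivalence superrigidity for malleable actions of $w$-rigid groups. \emph{Invent. Math.} \textbf{170} (2007), 243--295.

\bibitem[Pop06]{Pop06} S. Popa, On the superrigidity of malleable actions with spectral gap. \emph{J. Amer. Math. Soc.} \textbf{21} (2008), 981--1000.

\bibitem[PS09]{PS09} J. Peterson and T. Sinclair, On cocycle superrigidity for Gaussian actions. \emph{Ergodic Theory Dynam. Systems} \textbf{32} (2012), 249--272.

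\bibitem[PV08]{PV08} S. Popa and S. Vaes, Cocycle and orbit superrigidity for lattices in $\mathrm{SL}(n,\R)$ acting on homogeneous spaces. In \emph{Geometry, rigidity, and group actions}, Univ. Chicago Press, 2011, pp. 419--451.

\bibitem[Too80]{Too80} A.L. Toom, Stable and attractive trajectories in multicomponent systems. In \emph{Multicomponent random systems}, Dekker, New York, 1980, pp. 549--575.

\bibitem[Vae13]{Vae13} S. Vaes, Normalizers inside amalgamated free product von Neumann algebras. \emph{Publ. Res. Inst. Math. Sci.} \textbf{50} (2014), 695--721.

\bibitem[VV22a]{VV22a} S. Vaes and B. Verjans, Classification results for nonsingular Bernoulli crossed products. \emph{Studia Math.} \textbf{268} (2023), 91--120.

\bibitem[VV22b]{VV22b} S. Vaes and B. Verjans, Orbit equivalence superrigidity for type III$_0$ actions. arXiv:2205.15457.

\bibitem[VW17]{VW17} S. Vaes and J. Wahl, Bernoulli actions of type III$_1$ and $L^2$-cohomology. \emph{Geom. Funct. Anal.} \textbf{28} (2018), 518--562.

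\end{thebibliography}

\end{document}
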